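\documentclass[12pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{Ergodic Geodesic Flows\\with Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\vspace{-3em}

\begin{abstract}
We construct closed Riemannian manifolds of positive Ricci curvature with ergodic geodesic flow in every dimension $n\geq4$. The metrics are arbitrarily small smooth deformations of the product of a compact rank one symmetric space with an explicit positively curved $2$-sphere. This sphere has constant curvature outside three rotationally symmetric caps, which act on its geodesics as linked twists. Ergodicity of the deformed product is reduced to that of the scattering maps of one invariant submanifold. We compare the result with the two-dimensional example of Chen and Yang and with earlier constructions on product manifolds.
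\end{abstract}

\section{Introduction}\label{sec1}

The geodesic flow of a closed manifold of negative curvature is ergodic with respect to the Liouville measure, by the work of Hopf~\cite{Hopf} and Anosov~\cite{Anosov}. Some positive curvature can be allowed. Donnay~\cite{Donnay} obtained an ergodic flow on the $2$-sphere by attaching focusing caps to a hyperbolic surface. Related constructions were later found on all closed $3$-manifolds~\cite{KB}, on products with factors of dimension at most three~\cite{BG94}, and on products of spheres~\cite{BGR}. Each of these metrics has non-positive curvature on an open set.

Much less is known when the curvature is positive everywhere. The question of ergodicity for convex surfaces goes back to Donnay~\cite{Donnay} and to Knieper and Weiss~\cite{KW}. Burns and Matveev~\cite[Question~8.1.1]{BM} asked for an example of positive sectional curvature, without fixing the dimension. Very recently, Chen and Yang~\cite{CY} found one on the $2$-sphere.

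In dimensions greater than two the problem has remained open. To our knowledge, no ergodic example was known there even with positive Ricci curvature. Taking products does not help, because the energy of each factor is a first integral. In this paper, we destroy all such integrals by a small deformation and solve the problem for Ricci curvature in every dimension $n\geq4$.

\subsection{Deformed Product Metrics}\label{sec11}

Let $(B,g_B)$ be a compact rank one symmetric space of dimension at least two, for example a round sphere. Its sectional curvature is positive, its curvature tensor is parallel, and its geodesic flow is periodic, see~\cite{Besse}. Given a surface $(N,g_N)$ and a smooth function $a$ on $B\times N$, we consider the metric
\begin{equation}\label{eq:ga}
    g_a=g_B+e^{-a}g_N .
\end{equation}
Its geodesic flow has the Hamiltonian
\begin{equation}\label{eq:H}
    H=\tfrac12\left(|\xi|^2+e^{a}|\eta|^2\right),
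    \qquad \xi\in T^*B,\quad \eta\in T^*N,
\end{equation}
and we work on the level $H=\frac12$. Vectors and covectors on the factors are identified by $g_B$ and $g_N$.

\subsection{Stable and Unstable Leaves}\label{sec12}

Consider a smooth volume-preserving flow on a closed manifold. Suppose that, almost everywhere, the smallest Lyapunov exponent is negative and simple. Through each Lyapunov regular point with this property passes a strong stable manifold. It is an immersed line, tangent to the corresponding Oseledets direction, and its points are forward asymptotic. We call the union of the orbits through this line a {\it stable leaf}. {\it Unstable leaves} are defined by reversing time. In a cross-section of the flow, the leaves appear as curves.

We use Pesin's absolute continuity theorem, see~\cite{Pesin}, \cite[Part~II]{KS}, and~\cite[Chapter~8]{BP}. It says that the stable curves are covered by countably many compact, $C^1$-continuous families of arcs with the following properties. The conditional measures of the volume on the arcs are absolutely continuous. The holonomy along a family between two transversal hypersurfaces is absolutely continuous, and its Jacobian tends uniformly to $1$ when one hypersurface converges to the other in $C^1$. For a hypersurface $W$ in the section, this has two consequences.
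\begin{enumerate}[label=(P\arabic*)]
    \item If the stable leaves of a set of positive volume cross $W$ transversally, then the crossing points have positive measure in $W$.\label{P1}
    \item The points at which stable leaves cross $W$ transversally form a countable union of compact sets $K$, each of which has the following property, as do its compact subsets. Let $W_n$ be graphs over $W$ that converge to $W$ in $C^1$. Then, over all of $K$ except a set of measure $o(1)$, the graph $W_n$ is crossed transversally by leaves passing through $K$.\label{P2}
\end{enumerate}
For~\ref{P2}, note that the holonomy image of $K$, projected back to $W$, lies in a shrinking neighbourhood of $K$, and its measure tends to that of $K$.

\subsection{Main Result}\label{sec13}

\begin{theorem}\label{t1}
There is a smooth metric $g_N$ of positive curvature on $N=\mathbb{S}^2$ with the following property. For every compact rank one symmetric space $B$ with $\dim B\geq2$, there are arbitrarily $C^\infty$-small functions $a$ such that the geodesic flow of~\eqref{eq:ga} is ergodic and has positive entropy with respect to the Liouville measure.

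In particular, for every $n\geq4$, the manifold $\mathbb{S}^{n-2}\times\mathbb{S}^2$ carries a smooth metric of positive Ricci curvature with ergodic geodesic flow.
\end{theorem}
\begin{proof}
The first assertion is proved in Section~\ref{sec2}. The second follows because $g_0$ has positive Ricci curvature, and this condition is $C^2$-open.
\end{proof}

The theorem does not cover dimension three, and it does not give positive sectional curvature.

\section{Proof of Theorem~\ref{t1}}\label{sec2}

We first construct the surface $N$ and show that its unstable Jacobi fields grow at least linearly in time between visits to a compact cross-section. Jacobi fields on $B$ grow at most linearly, so one expanding direction survives the deformation. We then choose $a$ and compare invariant sets near a closed geodesic of $N$. The letters $c$ and $C$ denote positive constants that may change from line to line.

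\subsection{The Surface}\label{sec21}

Put $q_*=1/3$ and $p_*=\sqrt{1-q_*^2}$. On the unit sphere in $\mathbb{R}^3$, take the latitude $\psi$ and the longitude $\vartheta$ with poles $\pm e_1$ and with $e_3$ at $\psi=\vartheta=0$. Letting $\vartheta$ range over $\mathbb{R}/4\pi\mathbb{Z}$ gives a branched double cover $\widetilde S$. Let $N$ be its quotient by the involution $(\psi,\vartheta)\mapsto(-\psi,-\vartheta)$, which covers the half-turn about $e_3$.

Then $N$ is a sphere of curvature $1$ with three cone points. The pole has angle $4\pi$, and the points $(0,0)$ and $(0,2\pi)$ have angle $\pi$. We call the open disc of radius $\arccos q_*$ about the pole the {\it dome}, and the open discs of radius $\arccos p_*$ about the other two points the {\it tips}. These three {\it caps} are disjoint, since $\arccos q_*+\arccos p_*=\pi/2$.

In a cap, let $x\in[x_0,1]$ be the cosine of the distance to the centre, so that $x_0=q_*$ for the dome and $x_0=p_*$ for the tips. We replace the metric there by a metric in Funk's form~\cite{Funk},
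\begin{equation}\label{eq:funk}
    \frac{(1+h(x))^2}{1-x^2}\,dx^2+(1-x^2)\,d\vartheta^2,
\end{equation}
where $\vartheta$ now denotes the polar angle in the cap. Its curvature is $(1+h-xh')/(1+h)^3$, see, for example,~\cite{DMPS}. We take the same $h$ for both tips and require the following:
\begin{enumerate}[label=(C\arabic*)]
    \item $h$ is smooth and monotone, and near $x=1$ it equals $1$ for the dome and $-1/2$ for the tips;\label{C1}
    \item near $x=x_0$, one has $|h(x)|=x(1-x^2)\zeta^{-3/2}e^{-1/\zeta}$, where $\zeta=x^2-x_0^2$;\label{C2}
    \item $1+h-xh'>0$.\label{C3}
\end{enumerate}
Condition~\ref{C3} is automatic for the tips. For the dome it reads $(\log(1+h))'<1/x$, which can be arranged because $\log2<\log(1/q_*)$. By~\ref{C1} the cone points disappear, and by~\ref{C2} the metrics match to infinite order at the boundaries of the caps. This defines a smooth metric $g_N$ of positive curvature. Its geodesic flow on the unit tangent bundle $SN$ is denoted by $\Phi^t$.

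Consider a geodesic that crosses a cap with Clairaut constant $L$, where $0<L<L_0:=\sqrt{1-x_0^2}$. Put $R=\sqrt{1-L^2}$. The round chord with the same entry vector has half-length $\ell(L)$, given by $\cos\ell=x_0/R$. In~\eqref{eq:funk}, the derivative $d\vartheta/dx$ along the geodesic is the round one multiplied by $1+h$. Hence the exit vector is the round exit vector rotated about the centre through the angle $\sgn(h)\chi(L)$, where
\begin{equation}\label{eq:chi}
    \chi(L)=2L\int_{x_0}^{R}\frac{|h(x)|\,dx}{(1-x^2)\sqrt{R^2-x^2}} .
\end{equation}
This is the integral of $|h|\,d\vartheta$ along the round chord. Since the flow is smooth, $\chi$ extends smoothly to $L=0$, with $\chi(0)=\pi|h(1)|$.

\begin{prop}\label{prop1}
On $[0,L_0)$ one has $0<\chi\leq\pi|h(1)|$ and $(\chi/\ell)'<0$. In particular, $\chi'<0$. Near $L_0$,
\begin{equation}\label{eq:edge}
    \chi(L)=L\,\omega(L_0^2-L^2),\qquad \omega(S):=\sqrt{\pi/S}\;e^{-1/S}.
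\end{equation}
\end{prop}
\begin{proof}
Let $r_0=\arccos x_0$, and let $2\vartheta_0\leq\pi$ be the angle at the centre subtended by the round chord. Spherical trigonometry gives
$$
    \cos\vartheta_0=\frac{L}{R\tan r_0},
    \qquad
    \sin\ell=\sin r_0\sin\vartheta_0 .
$$
Write $\chi=2\vartheta_0\bar h$, where $\bar h$ is the angular mean of $|h|$ on the chord. This gives the bounds on $\chi$.

The point of the chord with polar angle $t\vartheta_0$, $|t|\leq1$, has distance $r$ from the centre, where $\cot r=\cot r_0\cos(t\vartheta_0)/\cos\vartheta_0$. This expression is non-decreasing in $\vartheta_0$, and hence so is $\bar h$. Moreover, $\ell$ is a strictly concave function of $\vartheta_0$ that vanishes at $0$, so $\vartheta_0/\ell$ has positive derivative in $\vartheta_0$. Since $d\vartheta_0/dL<0$, also at $L=0$, we obtain $(\chi/\ell)'<0$.

Finally, for small $S=L_0^2-L^2$, formula~\eqref{eq:chi} and~\ref{C2} give
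$$
    \chi=L\int_0^S\zeta^{-3/2}e^{-1/\zeta}(S-\zeta)^{-1/2}\,d\zeta .
$$
Taking $1/\zeta-1/S$ as the new variable yields~\eqref{eq:edge}.
\end{proof}

We write $\chi_1$ for the function of the dome and $\chi_2$ for that of the tips. A {\it free arc} of a geodesic is a maximal arc outside the open caps, possibly a single point. It develops onto an oriented great circle of the unit sphere, whose unit normal we write as $(p,-w,q)$. The triple $(p,w,q)$ is defined up to the half-turn $(p,w,q)\mapsto(-p,-w,q)$, and it satisfies
\begin{equation}\label{eq:rel}
    S_1+S_2=w^2,\qquad S_1:=p_*^2-p^2,\quad S_2:=q_*^2-q^2 .
\end{equation}

The dome is the full preimage of the discs about $\pm e_1$, and the tips form the full preimage of the disc about $e_3$. The great circle meets the former discs if $|p|<p_*$, and the latter if $|q|<q_*$. A passage through the dome preserves $p$ and acts by
\begin{equation}\label{eq:twist}
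    \varphi\mapsto\varphi-\sgn(p)\chi_1(|p|),
    \qquad\text{where}\quad (q,w)=\sqrt{1-p^2}\,(\sin\varphi,\cos\varphi).
\end{equation}
A passage through a tip is given by the same formula with $p$ and $q$ exchanged and with $\chi_2$ in place of $\chi_1$. Indeed, the exchange reverses the orientation, and $h$ has the opposite sign. When the Clairaut constant vanishes, the two signs give the same result, up to the half-turn in the case of a tip.

Call a free arc {\it good} if $|p|<p_*$ and $|q|<q_*$. On a good arc, $w\neq0$ by~\eqref{eq:rel}, so $(p,q)$ are local coordinates on the space of great circles. For a normal Jacobi field $v$, we define there
$$
    \cQ(v)=\frac{dp(v)\,dq(v)}{w}.
$$
A free arc that joins the dome to a tip is good. Hence all passages between two consecutive good arcs are of one kind.

\begin{prop}\label{prop2}
Suppose that two good arcs are separated by $k$ passages through the dome and by no others. Then $dp$ is unchanged, and $dq/w$ is replaced by $dq/w+\Gamma\,dp$, where
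$$
    \Gamma\geq k\,\ell\,|(\chi_1/\ell)'|>0 .
$$
If $k\chi_1<2\ell$, then $\Gamma\geq k|\chi_1'|$. Here the functions are evaluated at $|p|$. The same holds for the tips, with $p$ and $q$ exchanged. In particular, $\cQ(v)$ is non-decreasing from one good arc to the next.
\end{prop}
\begin{proof}
We may assume $p\geq0$. From~\eqref{eq:twist},
$$
    \frac{dq}{w}=d\varphi-\frac{p\tan\varphi}{1-p^2}\,dp,
    \qquad
    \Gamma=k|\chi_1'|+\frac{p}{1-p^2}\bigl(\tan\varphi-\tan(\varphi-k\chi_1)\bigr).
$$
The condition $|q|<q_*$ means $|\tan\varphi|<\cot\ell$. It defines intervals separated by gaps of length $2\ell$. If $k\chi_1<2\ell$, both angles lie in the same interval, and the second term of $\Gamma$ is non-negative. Otherwise this term is at least
$$
    -\frac{2p\cot\ell}{1-p^2}=-2|\ell'|\geq-\frac{k\chi_1|\ell'|}{\ell}.
$$
In both cases the claim follows from $|\chi_1'|-\chi_1|\ell'|/\ell=\ell\,|(\chi_1/\ell)'|$.
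\end{proof}

From now on, $\widetilde S$ denotes the smooth surface of revolution obtained by modifying only the two lifts of the dome.

\begin{prop}\label{prop3}
Almost every geodesic of $N$ meets a tip. Every geodesic that meets a tip has infinitely many passages of both kinds, in the future and in the past.
\end{prop}
\begin{proof}
A geodesic that avoids the tips lifts to a geodesic of $\widetilde S$. It has $|p|\leq p_*$, since otherwise $|q|<q_*$. For $|p|<p_*$, successive crossings of the equator differ in longitude by $\pi+\chi_1(|p|)$. For almost every $p$, these crossings are dense in the equator, and so the geodesic meets a tip.

Successive passages through the tips rotate the corresponding angle $\varphi$ by a fixed amount in $(0,\pi/2]$. The intervals on which $|p|<p_*$ are longer than $\pi/2$, so one of them is reached. The next cap is then the dome. After that, the geodesic follows a geodesic of $\widetilde S$ that has come from the disc of a tip. This geodesic is periodic or quasi-periodic, so it enters such a disc again. The statement about the past follows by reversing time.
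\end{proof}

\subsection{Expansion on the Surface}\label{sec22}

Let $\Sigma\subset SN$ be the set of vectors that enter a tip transversally. It consists of two open annuli, and its tangent vectors are identified with normal Jacobi fields. For $\delta>0$, put
$$
    \Sigma_\delta=\Sigma\cap\{|q|\leq q_*-\delta\}.
$$
This set is compact, but the return time to it is unbounded.

\begin{prop}\label{prop4}
There are continuous, transversal, invariant line fields $E^u$ and $E^s$ on $\Sigma$ with the following property. For every $\delta>0$ there is $c>0$ such that
\begin{equation}\label{eq:linear}
    |D\Phi^tv|\geq c\,(1+t)\,|v|,\qquad v\in E^u(z),
\end{equation}
whenever $t\geq0$ and $z,\Phi^tz\in\Sigma_\delta$. The same holds for $E^s$ in reversed time.
\end{prop}
\begin{proof}
Let $E^u(z)$ be the set of $v$ such that $\cQ(v)\geq0$ on all good arcs of the geodesic of $z$. It is an intersection of nested closed sectors, and hence is itself a closed sector, possibly a line. It suffices to consider small $\delta$.

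\smallskip
{\it Step 1: a single visit.} For $z\in\Sigma_\delta$, choose good arcs before and after $z$ with passages of both kinds between them. Let $\cQ_-$ and $\cQ_+$ be the forms on these arcs. By Proposition~\ref{prop2}, the difference $\cQ_+-\cQ_-$ is positive definite. Good arcs persist under small changes of $z$. By compactness, they can be chosen within a bounded time of $z$ and so that
\begin{equation}\label{eq:visit}
    \cQ_+(v)-\cQ_-(v)\geq c|v|^2,\qquad |\cQ_\pm(v)|\leq C|v|^2 .
\end{equation}
Thus, on $E^u$, the form $\cQ_+$ is comparable to $|v|^2$, and it grows exponentially with the number of visits to $\Sigma_\delta$. Similarly, $\cQ(v)>0$ on every good arc for non-zero $v\in E^u$.

\smallskip
{\it Step 2: two types of excursions.} An {\it excursion} is a piece of an orbit between consecutive visits to $\Sigma_\delta$, or the whole past before a first visit. We claim that, for $v\in E^u$:
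\begin{enumerate}[label=(\alph*)]
    \item a finite excursion of duration $t$ multiplies $|v|$ by at least $c(1+t)$;\label{ex:a}
    \item along an infinite excursion, $\cQ(v)\to0$ in the past.\label{ex:b}
\end{enumerate}
Only long excursions need to be considered.

The geodesics that meet no cap are those with $(p,w,q)=(\pm p_*,0,\pm q_*)$. We call them {\it corner geodesics}. They are closed, and in each turn of length $2\pi$ they touch the dome twice and a tip once. Fix a small neighbourhood $U\subset SN$ of these orbits. Then fix $p_0<p_*$ close to $p_*$ with $\chi_1(p_0)/\pi$ irrational, and finally take $\delta$ small.

Apart from its initial passage, an excursion only grazes the tips. Over any bounded time it is therefore close to a geodesic of $\widetilde S$, and $|p|$ changes little. The geodesics of $\widetilde S$ with $|p|$ near $p_0$ pass close to the centre of a tip within a bounded time, in both directions. Hence a long excursion satisfies either $|p|<p_0$ on all its free arcs, or $|p|>p_0$ on all of them. In the second case it stays in $U$, except for bounded pieces at its ends. This follows by compactness, since as $p_0\to p_*$ and $\delta\to0$, its segments converge to segments that meet no cap.

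\smallskip
{\it Step 3: the case $|p|<p_0$.} On the good arcs, $|w|\geq c$ by~\eqref{eq:rel}. Put $V_1=|dp(v)|$ and $V_2=|dq(v)/w|$. By Proposition~\ref{prop2}, a run of $k$ passages through the dome keeps $V_1$ and adds at least $ckV_1$ to $V_2$. The runs are separated by single passages through a tip. Before such a passage $V_2\geq cV_1$, and after it
$$
    V_1^{\rm new}\geq(1-C\chi_2)V_1+c|\chi_2'|V_2,
    \qquad
    V_2^{\rm new}\geq(1-C\chi_2)V_2 .
$$
These constants do not depend on $\delta$, and $\chi_2/|\chi_2'|\to0$ as $\delta\to0$ by~\eqref{eq:edge}. So neither $V_1$ nor $V_1+V_2$ ever decreases.

In a finite excursion, \eqref{eq:visit} shows that, after a bounded time, $V_1$ is at least $c$ times the initial norm of $v$. The number of passages through the dome is at least $ct$, which proves~\ref{ex:a}. In an infinite excursion, $V_2$ is bounded and the sum of $V_1$ over all passages through the dome is finite. Hence $\cQ=V_1V_2\to0$, which proves~\ref{ex:b}.

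\smallskip
{\it Step 4: the case $|p|>p_0$.} Put $S=\max(S_1,S_2)$. This is positive by~\eqref{eq:rel}, because the orbit is not a corner geodesic. In this step, $o(1)$ and $\sim$ refer to shrinking $U$. Cut the part of the excursion in $U$ into turns, at points away from the caps, and let $\Delta$ denote the change over a turn.

The caps are strictly convex, so a turn contains at most two passages through the dome and one through a tip. By~\eqref{eq:edge} and~\eqref{eq:twist}, a passage through the dome keeps $S_1$ and changes $w$ by an amount $\sim pq\,\omega(S_1)$. A passage through a tip keeps $S_2$ and changes $w$ by an amount $\sim pq\,\omega(S_2)$. Thus $w$ is monotone, and during a turn the normal moves by $O(\omega(S))$, which is smaller than any power of $S$. In particular, if $S_i\geq S/2$ at the start of a turn, then all possible passages of the corresponding kind take place. Consequently,
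\begin{equation}\label{eq:drift}
    |\Delta w|\geq c\,\omega(S),
    \qquad\text{and so}\qquad
    \sum_{\rm turns}\omega(S)\leq C .
\end{equation}

Call a turn {\it balanced} if $\min(S_1,S_2)\geq S/2$ at its start. In any other turn, $|\Delta S|\leq C\omega(2S/3)$, and hence $|\Delta(1/S)|\leq C\omega(S)$. By~\eqref{eq:drift}, these turns make a bounded contribution to the total variation of $1/S$.

In a balanced turn, all three passages occur and all free arcs are good. The quantities $w$, $S_i$, and $\omega(S_i)$ are constant up to factors $1+o(1)$. Put
$$
    A=2p_*q_*|w|,\qquad \mu=\frac{A\sqrt{\omega(S_1)\omega(S_2)}}{S^2}=o(1).
$$
By~\eqref{eq:rel}, we have $|\Delta S_1|\sim A\,\omega(S_2)$ and $|\Delta S_2|\sim2A\,\omega(S_1)$. So the change of the larger of $S_1,S_2$ is governed by the smaller of $\omega(S_1),\omega(S_2)$. The two can exchange roles during the turn only if $\omega(S_1)\sim\omega(S_2)$. Therefore,
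\begin{equation}\label{eq:dS}
    |\Delta(1/S)|\leq(2+o(1))\,\mu .
\end{equation}

Let $\nu=|dp(v)/dq(v)|$. By Proposition~\ref{prop2}, a passage through the dome multiplies $\cQ$ by $1+\Gamma_1|w|\nu$, and a passage through a tip multiplies it by $1+\Gamma_2|w|/\nu$, where
$$
    \Gamma_1\geq|\chi_1'|\sim\frac{2p_*^2\,\omega(S_1)}{S_1^2},
    \qquad
    \Gamma_2\geq|\chi_2'|\sim\frac{2q_*^2\,\omega(S_2)}{S_2^2}.
$$
If one of the three factors exceeds $1+3\mu$, then $\Delta\log\cQ\geq(3-o(1))\mu$. Otherwise $\nu$ is constant up to a factor $1+o(1)$, and
$$
    \Delta\log\cQ\geq(1-o(1))\,|w|\left(2|\chi_1'|\nu+\frac{|\chi_2'|}{\nu}\right)
    \geq(2\sqrt2-o(1))\,\mu
$$
by the inequality of arithmetic and geometric means. In both cases, \eqref{eq:dS} gives $\Delta\log\cQ\geq|\Delta(1/S)|$. Thus, up to an additive constant, $\log\cQ$ grows at least by the total variation of $1/S$.

Within a bounded time of a visit to $\Sigma_\delta$, the orbit stays away from the corner geodesics, so $S\geq c$ there. Let $S_{\min}$ be the minimum of $S$ over the turns of a finite excursion. Then $\cQ$ grows at least by the factor $c\,e^{2/S_{\min}}$, whereas~\eqref{eq:drift} gives $t\leq Ce^{1/S_{\min}}$. Together with~\eqref{eq:visit}, this proves~\ref{ex:a}. In an infinite excursion, \eqref{eq:drift} forces $S\to0$ in the past, which proves~\ref{ex:b}.

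\smallskip
{\it Step 5: conclusion.} By Step~1 and~\ref{ex:b}, $\cQ(v)\to0$ in the past for every $v\in E^u(z)$. If the sector $E^u(z)$ had interior points, $\cQ$ would tend to zero as a quadratic form on $T_z\Sigma$. This is impossible, because its determinant relative to the invariant area form $dp\wedge dq/w$ is a non-zero constant. So $E^u$ is a line field. Its graph is closed, since good arcs persist, and hence it is continuous. Reversing time gives a line field $E^s$ on which $\cQ<0$, so the two fields are transversal.

If an orbit segment of duration $t$ consists of $k$ excursions, the longest one lasts at least $t/k$. Apply~\ref{ex:a} to this excursion, and Step~1 to the parts before and after it. The exponential growth in $k$ absorbs the factor $1/k$, and~\eqref{eq:linear} follows.
\end{proof}

The fixed curve of the reflection $\psi\mapsto-\psi$ of $N$ is a closed geodesic $\gamma_0$. It passes through the centres of both tips, so it is hyperbolic by Proposition~\ref{prop4}. We fix its orientation.

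\begin{prop}\label{prop5}
The flow $\Phi^t$ is ergodic. The stable and unstable manifolds of $\gamma_0$ meet $\Sigma$ in dense sets of curves tangent to $E^s$ and $E^u$, respectively. Each of these curves can be prolonged in both directions until it leaves any given $\Sigma_\delta$ or has infinite length.
\end{prop}
\begin{proof}
By Propositions~\ref{prop3} and~\ref{prop4}, the transverse Lyapunov exponents are non-zero almost everywhere. The unstable curves of typical points, and those of $\gamma_0$, are tangent to $E^u$, because a component along $E^s$ would grow in the past.

We first show that the unstable curve through almost every point has the prolongation property. Suppose that a maximal half of such a curve has finite length and stays in $\Sigma_\delta$. The time shift between this curve and the strong unstable manifold is the integral of the Liouville form along the curve, so it is bounded. By maximality, the curve is then the projection along the flow of an entire half of that manifold.

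If this happens on a set of positive measure, recurrence gives an orbit with infinitely many successive half-curves of this kind, on the same side and of bounded length. They are disjoint graphs over one half of the strong unstable manifold. Hence every orbit through the first of them meets all the others, in the same order. By~\eqref{eq:linear}, their lengths tend to infinity, a contradiction. The same argument excludes a terminal piece of finite length on the unstable manifold of $\gamma_0$, with translations by the period in place of recurrence. Stable curves are treated by reversing time.

Thus, near any point of $\Sigma$, almost all points have stable and unstable curves of uniform length, tangent to continuous transversal line fields. Each of these stable curves crosses each of these unstable curves. By Hopf's argument and absolute continuity, the Birkhoff averages of continuous functions are locally constant almost everywhere on $\Sigma$. The two annuli are joined by the orbits near $\gamma_0$, and almost every orbit meets $\Sigma$. So the flow is ergodic.

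The unstable curve of a typical point near $\gamma_0$ crosses the stable manifold of $\gamma_0$. The backward orbit of such a point is dense, and hence so is this manifold. The argument for the unstable manifold is symmetric.
\end{proof}

\subsection{The Deformed Product}\label{sec23}

Fix a closed disc $D$ inside one tip, disjoint from $\gamma_0$. Fix $\delta$ so small that every passage through this tip that meets $D$ starts in $\Sigma_{2\delta}$. From now on, $a$ is supported in $B\times D$.

The set $\eta\neq0$ is invariant and has full measure. On it, we use the variables
$$
    z=\eta/|\eta|\in SN,\qquad \rho=\xi/|\eta|\in TB,
$$
and the time $\tau$ given by $d\tau=|\eta|\,dt$. By~\eqref{eq:H}, the point of $B$ moves with velocity $\rho$, and
\begin{equation}\label{eq:motion}
    \frac{D\rho}{d\tau}=\frac{e^a}{2}\bigl((X_Na)\,\rho-\nabla_Ba\bigr),
    \qquad
    \frac{dz}{d\tau}=e^a\Bigl(X_N-\frac12(\partial_\perp a)\,V\Bigr).
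\end{equation}
Here $X_N$ generates $\Phi^t$, the field $V$ rotates the fibres of $SN$, and $\partial_\perp$ is the derivative on $N$ in the direction normal to $z$.

Put $\widehat\Sigma=\Sigma_\delta\times TB$. Outside the support of $a$, a tangent vector taken modulo the flow direction is a pair $(v,Y)$. Here $v$ is a normal Jacobi field on $N$, and $Y$ is a Jacobi field along the geodesic of $B$ with velocity $\rho$. Let $\mathrm{R}$ be the curvature tensor of $B$. For a parameter $\kappa\in(0,1]$, we use the norm $|v|+\|Y\|$, where
$$
    \|Y\|=\frac{\kappa|Y|+\cE(Y)}{1+|\rho|},
    \qquad
    \cE(Y)^2=|Y'|^2+\langle\mathrm{R}(Y,\rho)\rho,Y\rangle .
$$
The resulting metric on $TB$ is complete. The product flow conserves $\cE$, because $\mathrm{R}$ is parallel. Hence, in time $\tau$, it multiplies $\|Y\|$ by at most $1+\kappa\tau$. We need a similar estimate for the deformed flow that is uniform in $\rho$.

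\begin{prop}\label{prop6}
Fix $\kappa$ and $\Theta>0$. Along an orbit segment of duration $\tau\leq\Theta$ with ends outside the support of $a$, the image $(v_1,Y_1)$ of a unit vector $(v,Y)$ satisfies
$$
    v_1=D\Phi^\tau v+o(1),
    \qquad
    \|Y_1\|\leq\bigl(1+C\kappa(1+\tau)\bigr)\|Y\|+o(1)
$$
as $\|a\|_{C^2}\to0$, uniformly over all such segments. The constant $C$ depends only on $B$.
\end{prop}
\begin{proof}
By~\eqref{eq:motion}, $z(\tau)$ is uniformly close to $\Phi^\tau z(0)$, so the first relation makes sense in local charts. If $|\rho|\leq2$ initially, both relations follow by continuity.

Otherwise $|\rho|\geq1$ along the segment. In terms of the direction of $\rho$ and $r=\log|\rho|$, the system is the vector field
$$
    \mathcal X=e^rX_B+X_N+Z
    \qquad\text{on}\quad SB\times[0,\infty)\times SN .
$$
Here $X_B$ is the geodesic field of $B$, and $\|Z\|_{C^1}=o(1)$ in the product metric. Modulo $\mathcal X$, a variation can be written uniquely as $Y_0+r_1\partial_r+\theta X_N+v$, with $Y_0$ in the contact hyperplane of $SB$. The flow of $X_B$ preserves this hyperplane and the norm $|Y_0|$ induced on it by $\cE$.

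In the variational equation, we eliminate $X_B$ by means of the congruence $e^rX_B\equiv-X_N-Z$ modulo $\mathcal X$. No unbounded coefficient then remains, apart from the isometric transport of $Y_0$. We obtain
$$
    \frac{d|Y_0|}{d\tau}=o(1),\qquad
    \frac{dr_1}{d\tau}=o(1),\qquad
    \frac{d\theta}{d\tau}=-r_1+o(1),
$$
and $v$ satisfies the Jacobi equation up to $o(1)$. All errors are relative to $|Y_0|+|r_1|+|\theta|+|v|$. At the ends of the segment $Z=0$, so the variation corresponds to a pair $(v,Y)$ with
$$
    \cE(Y)=e^r\sqrt{|Y_0|^2+r_1^2},
    \qquad
    e^r|\theta|\leq|Y|\leq e^r|\theta|+C|Y_0| .
$$
Since $r$ changes by $o(1)$, integration gives the claim.
\end{proof}

On $\widehat\Sigma$, write $v=v^u+v^s$ according to $E^u\oplus E^s$, and define the cones
$$
    \cC_\alpha=\bigl\{(v,Y):\ |v^s|+\|Y\|\leq\alpha|v^u|\bigr\}.
$$

\begin{prop}\label{prop7}
There is $\kappa$ such that the following holds for all sufficiently $C^2$-small $a$.
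\begin{enumerate}[label=(\roman*)]
    \item A vector of $\cC_1$ lies in $\cC_{1/2}$ at every return to $\widehat\Sigma$ after a fixed number of returns. Its expansion factor tends uniformly to infinity with the number of returns.
    \item At almost every point, the largest Lyapunov exponent is positive and simple, and the unstable leaf meets $\widehat\Sigma$ in curves tangent to $\cC_{1/2}$.
\end{enumerate}
The same statements hold in reversed time, with $E^u$ and $E^s$ exchanged.
\end{prop}
\begin{proof}
Take $\Theta$ large and put $\kappa=1/\Theta$. A {\it block} is a piece of an orbit that starts in $\widehat\Sigma$ and ends at the first visit after time $\Theta$. Split it at the moment when the orbit leaves the tip following its last earlier visit. The first part lasts $\tau_1\leq\Theta+C$, and Proposition~\ref{prop6} applies to it. The second part, of arbitrary duration $\tau_2$, avoids $D$ and so follows the product flow.

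Extend $E^u$ and $E^s$ along the flow $\Phi^t$. Since they are continuous, the derivatives over the two parts are block diagonal with respect to $(v^u,v^s,Y)$, up to $o(1)$ in the first part. By~\eqref{eq:linear}, applied with $\delta/2$, and by preservation of area, the norms of the three diagonal blocks are
$$
    \lambda_i\geq c(1+\tau_i),
    \qquad \text{at most } C/\lambda_i,
    \qquad \text{at most } 1+C\kappa(1+\tau_i).
$$
The last bound does not exceed $1+C\kappa\lambda_i$. Hence the derivative over the whole block has the form
$$
    \lambda(\Pi+\mathcal R),
    \qquad
    \lambda=\lambda_1\lambda_2\geq c\Theta,
    \qquad
    \|\mathcal R\|\leq C/\Theta+o(1),
$$
where $\Pi$ is isometric on $E^u$ and vanishes on the other components. The constants do not depend on $\Theta$. We fix $\Theta$ large and then take $a$ small. A block then maps $\cC_1$ into $\cC_{C/\Theta}$ and expands its vectors by at least $c\lambda>2$. At the intermediate visits of the next block, the aperture grows by at most a constant factor, and the norm decreases by at most a constant factor. A block contains a bounded number of visits, so~(i) follows.

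An orbit that never meets $\Sigma_{2\delta}\times TB$ follows the product flow. By Proposition~\ref{prop5}, such orbits form a null set. So, along almost every orbit, the number of blocks grows at least linearly in time. Our norm is equivalent to the usual one on compact sets, to which almost every orbit returns. Hence the largest exponent is positive. The second exterior power of the derivative over a block has norm at most $C\lambda^2/\Theta$, so this exponent is simple.

A vector that ends a block outside $\cC_1$ has been expanded by at most $C\lambda/\Theta$. Therefore, the top Oseledets direction eventually enters $\cC_1$. By~(i) and recurrence, it lies in $\cC_{1/2}$ at almost every point of $\widehat\Sigma$. In the past, the tangent lines of the strong unstable manifold of a typical point converge to this direction, along the returns to a Pesin set. They therefore lie in $\cC_1$ at arbitrarily early visits, and~(i) completes the proof of~(ii).
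\end{proof}

Outside the support of $a$, we identify $TB$ with the open disc bundle
$$
    \mathbb D=\{\xi\in T^*B:\ |\xi|<1\}
$$
by $\rho=\xi/\sqrt{1-|\xi|^2}$. The motion in $B$ defines a flow $T_\tau$ on $\mathbb D$. It preserves $|\xi|$ and the symplectic volume, which is finite.

Choose a small box in $\Sigma_{2\delta}$ around a point of $\gamma_0$. Take coordinates $(u,s)$ in it whose axes are the local unstable and stable curves. Since $\gamma_0$ avoids $D$, the return map along $\gamma_0$ has the form
\begin{equation}\label{eq:F}
    F(u,s,\xi)=\bigl(F_N(u,s),\,T_{\tau(u,s)}\xi\bigr),
\end{equation}
independently of $a$. In the product of the box with $\mathbb D$, consider the hypersurfaces
$$
    W^u=\{s=0\},\qquad W^s=\{u=0\}.
$$

\begin{prop}\label{prop8}
If $a$ is sufficiently $C^2$-small, then the unstable leaf of almost every point crosses $W^s$ transversally, and its stable leaf crosses $W^u$ transversally.
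\end{prop}
\begin{proof}
The length of a curve tangent to $\cC_{1/2}$ is comparable to that of its projection to $\Sigma_\delta$. If this length is finite, the curve stays in a compact set. The prolongation argument in the proof of Proposition~\ref{prop5} therefore applies in $\widehat\Sigma$, with Proposition~\ref{prop7} in place of~\eqref{eq:linear}. So almost every point of $\Sigma_{2\delta}\times TB$ lies on an unstable curve whose projection has a fixed length $c$, independent of $a$.

Suppose that, for a sequence $a_k\to0$, the orbits through some curves of this kind miss $W^s$. A subsequence of the projections converges to a non-constant Lipschitz curve tangent to the cone $|v^s|\leq|v^u|/2$. By Proposition~\ref{prop5}, this curve crosses the stable manifold of $\gamma_0$. Hence $\Phi^t$ carries a subarc of it, in finite time, into the box, with its ends on opposite sides of $\{u=0\}$. By~\eqref{eq:motion}, the same holds for the curves of the deformed flows when $k$ is large, whatever the values of $\rho$. This is a contradiction.

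The crossing is transversal, because the tangent space of $W^s$ is $\{v^u=0\}$. Stable leaves are treated by reversing time.
\end{proof}

\subsection{The Choice of the Deformation}\label{sec24}

By Proposition~\ref{prop5}, some geodesic $\gamma_1$ that is transversally homoclinic to $\gamma_0$ meets the interior of $D$. The associated horseshoe contains distinct homoclinic geodesics $\gamma_j$, $j\geq2$, which follow $\gamma_1$ twice, with longer and longer stays near $\gamma_0$ in between. They accumulate only on $\gamma_0\cup\gamma_1$, and we may assume that all of them meet the interior of $D$.

None of these geodesics is the reverse of another, so their intersections and self-intersections form a countable set. Hence each $\gamma_j$, $j\geq2$, contains a short arc with a neighbourhood $D_j\subset D$ that meets $\gamma_j$ only in this arc and meets no other $\gamma_i$.

Let $\beta_j\geq0$ be a smooth function supported in $D_j$, with vanishing normal derivative along $\gamma_j$. We require that it have integral $1$ along $\gamma_j$, and that its support there lie in a subarc whose length tends to $0$ as $j\to\infty$. Choose finitely many smooth functions on $B$ whose $2$-jets span the space of $2$-jets at every point. Let $(f_j)$ be a sequence in which each of them occurs infinitely often. We put
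\begin{equation}\label{eq:a}
    a=\sum_{j\geq2}\varepsilon_jf_j\beta_j,\qquad \varepsilon_j>0 .
\end{equation}
If the $\varepsilon_j$ decrease fast enough, then $a$ is smooth and as $C^\infty$-small as we wish.

By~\eqref{eq:motion}, an orbit whose $z$-component starts on $\gamma_j$ remains on $\gamma_j$. Choose points $(u_j,0)$ and $(0,s_j)$ of the box at which $\gamma_j$ leaves and arrives. The transition map $\Psi_j$ along $\gamma_j$ then satisfies
$$
    \Psi_j(u_j,0,\xi)=(0,s_j,\sigma_j\xi).
$$
The {\it scattering map} $\sigma_j\colon\mathbb D\to\mathbb D$ is a Poincar\'e map of the geodesic flow of the totally geodesic submanifold $B\times\gamma_j$. So it is a symplectic diffeomorphism.

\begin{prop}\label{prop9}
If the $\varepsilon_j$ are small enough, then every measurable set $\Omega\subset\mathbb D$ that is invariant, modulo null sets, under all $T_\tau$ and all $\sigma_j$ has zero or full measure.
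\end{prop}
\begin{proof}
Let $\hat\sigma_j$ be the transition across the subarc that supports $\beta_j$. It differs from $\sigma_j$ by maps $T_\tau$ on both sides, so it preserves $\Omega$. Put $I=|\xi|^2/2$. By~\eqref{eq:H}, the derivative of $I$ with respect to the $g_N$-arclength along $\gamma_j$ is $-\frac12|\eta|\,\varepsilon_j\beta_j\,df_j(\xi)$. Since the subarcs shrink, for sufficiently small $\varepsilon_j$ we have
\begin{equation}\label{eq:melnikov}
    \frac{I\circ\hat\sigma_j-I}{\varepsilon_j}
    +\frac12\sqrt{1-|\xi|^2}\;df_j(\xi)\longrightarrow0,
    \qquad j\to\infty,
\end{equation}
in $C^1$ on compact subsets of $\mathbb D$.

In the sense of distributions, the indicator $\one_\Omega$ Poisson commutes with $I$, and hence with every $I\circ\hat\sigma_j$. By~\eqref{eq:melnikov}, it commutes with the function $\xi\mapsto df(\xi)$ for each of the chosen $f$.

At a point with $\xi\neq0$, the differentials of these functions span the cotangent space. Indeed, a tangent vector with horizontal part $Y$ and vertical part $Y'$ is annihilated by all of them only if
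$$
    \nabla^2f(Y,\xi)+df(Y')=0
$$
for every $2$-jet $f$, which forces $Y=Y'=0$. So $\one_\Omega$ is locally constant almost everywhere off the zero section. The complement of the zero section is connected, because $\dim B\geq2$.
\end{proof}

\subsection{Ergodicity}\label{sec25}

Fix $a$ as in~\eqref{eq:a}, so that Propositions~\ref{prop7}--\ref{prop9} hold. For a function $\phi\in L^2(\mathbb D)$, let $\bar\phi$ be its average over the closed orbits of $T_\tau$. The frequency of these orbits is proportional to $|\rho|$, which has an absolutely continuous distribution. Expanding in Fourier series along the orbits and applying the Riemann--Lebesgue lemma, we find
\begin{equation}\label{eq:RL}
    \phi\circ T_\tau\rightharpoonup\bar\phi
    \qquad\text{weakly in $L^2$ as }\tau\to\infty .
\end{equation}

Let $W$ be a hypersurface $s=\varsigma(u,\xi)$, defined near $u=0$, with $\varsigma(0,\xi)$ equal to a constant $s_*$. We restrict $\xi$ to a compact set $|\xi|\leq\mathrm{const}<1$, which is preserved by~\eqref{eq:F}. For large $n$, let $P_n(u',\xi)$ be the point of $W$ with last coordinate $\xi$ that stays in the box for $n$ iterations of $F$ and then has first coordinate $u'$. The map $P_n$ is a diffeomorphism onto its image.

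\begin{prop}\label{prop10}
Let $K\subset W^u$ be a compact set as in~\ref{P2}. There are sets $K_n$ of pairs $(u',\xi)$ such that $\one_{K_n}\rightharpoonup\overline{\one_K}$ weakly in $L^2$, and such that at every point of $P_n(K_n)$ the hypersurface $W$ is crossed transversally by a stable leaf passing through $K$.
\end{prop}
\begin{proof}
We use the standard estimates behind the inclination lemma for the saddle $F_N$. An orbit of length $n$ in the box is determined by its initial coordinate $s$ and its final coordinate $u'$. Its initial $u$-coordinate and its final $s$-coordinate are exponentially small in $C^1$ as functions of $(s,u')$. Its total time $\tau_n(s,u')$ tends to infinity and has bounded first derivatives.

It follows that the $s$-coordinate of $P_n$ is exponentially $C^1$-close to $s_*$. By~\eqref{eq:F}, the last coordinate of $F^nP_n(u',\xi)$ is
$$
    \xi'=T_{\tau_n(s_*,u')}\,\tilde\xi ,
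$$
where, for fixed $u'$, the map $\xi\mapsto\tilde\xi$ tends to the identity in $C^1$. The derivatives of $\xi$ with respect to $(u',\xi')$ are $O(n)$. Therefore, $F^nW$ is a graph over $W^u$ that converges to $W^u$ in $C^1$.

Let $K_n$ consist of those $(u',\xi)$ for which $(u',\xi')$ belongs to $K$ and not to the exceptional set in~\ref{P2}. The Jacobian of $(u',\xi)\mapsto(u',\xi')$ tends to $1$. Hence
$$
    \one_{K_n}(u',\xi)=\one_K\bigl(u',T_{\tau_n(s_*,u')}\tilde\xi\bigr)+o(1)
    \qquad\text{in }L^2 .
$$
Changing the variable from $\xi$ to $\tilde\xi$ and applying~\eqref{eq:RL} gives the weak limit.
\end{proof}

\begin{prop}\label{prop11}
The geodesic flow of $g_a$ is ergodic.
\end{prop}
\begin{proof}
Suppose not. Then there are a continuous function with forward and backward Birkhoff averages $f^+$ and $f^-$, and a number $b$, such that the invariant sets
$$
    A^+=\{f^+>b\},\qquad A^-=\{f^-<b\}
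$$
both have positive measure. A stable leaf that meets $A^+$ is contained in it, and the same holds for unstable leaves and $A^-$. Since $f^+=f^-$ almost everywhere, $A^+\cap A^-$ is a null set.

Let $G^+\subset W^u$ be the set of points at which a stable leaf contained in $A^+$ crosses $W^u$ transversally. Define $G^-\subset W^s$ similarly, using unstable leaves and $A^-$. By Proposition~\ref{prop8} and~\ref{P1}, both sets have positive measure in their hypersurfaces. Put
$$
    \Omega=\Bigl\{\xi\in\mathbb D:\ \int\overline{\one_{G^+}}(u,\xi)\,du>0\Bigr\}.
$$
This set has positive measure and is invariant under $T_\tau$. Almost every point of $G^+$ has its last coordinate in $\Omega$.

We claim that $\Omega$ is invariant under $\sigma_j$. Let $W$ be the image under $\Psi_j$ of a neighbourhood of $\{u=u_j\}$ in $W^u$. It contains $\{(0,s_j)\}\times\mathbb D$. By Proposition~\ref{prop7}(i), applied to a vector of $E^u$, it is transversal to $W^s$ there. So Proposition~\ref{prop10} applies to $W$ and to any compact $K\subset G^+$ as in~\ref{P2}. It gives
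$$
    \Psi_j^{-1}P_n(K_n)\subset G^+ .
$$
Let $\xi_n(u',\xi)$ be the last coordinate of $\Psi_j^{-1}P_n(u',\xi)$. Since $\Psi_j^{-1}P_n$ is a diffeomorphism onto its image in $W^u$, we obtain
$$
    \iint\one_{K_n}\cdot\bigl(\one_{\mathbb D\setminus\Omega}\circ\xi_n\bigr)\,du'\,d\xi=0 .
$$
For fixed $u'$, the maps $\xi_n$ converge to $\sigma_j^{-1}$ in $C^1$. Hence the second factor converges strongly in $L^2$, while the first converges weakly. In the limit, $\overline{\one_K}$ vanishes almost everywhere outside $\{\xi\in\sigma_j\Omega\}$. Countably many sets $K$ exhaust $G^+$ up to a null set, so $\Omega\subset\sigma_j\Omega$ modulo null sets. Equality follows because $\sigma_j$ preserves a finite measure. By Proposition~\ref{prop9}, the set $\Omega$ has full measure.

We can therefore choose compact sets $K\subset G^+$ and $K'\subset G^-$, as in~\ref{P2} and its unstable version, such that
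\begin{equation}\label{eq:positive}
    \iiint\one_{K'}(s_*,\xi)\,\overline{\one_K}(u',\xi)\,ds_*\,du'\,d\xi>0 .
\end{equation}
Apply Proposition~\ref{prop10} to each of the hypersurfaces $\{s=s_*\}$. For each large $n$, the triples $(s_*,u',\xi)$ are then coordinates on a subset of the cross-section with non-empty interior. The point with these coordinates lies in $A^+$ if $(u',\xi)$ belongs to the set $K_n$ corresponding to $s_*$.

On the other hand, for fixed $u'$, these points form a graph over $W^s$ that converges to $W^s$ in $C^1$. By~\ref{P2}, they lie in $A^-$ for all $(s_*,\xi)\in K'$ outside a set of measure $o(1)$. Hence the lower limit of the measure of the triples whose points lie in $A^+\cap A^-$ is at least the integral~\eqref{eq:positive}. So $A^+\cap A^-$ has positive measure, a contradiction.
\end{proof}

The entropy is positive by Proposition~\ref{prop7}(ii) and Pesin's formula, which expresses it as the integral of the sum of the positive Lyapunov exponents, see~\cite{BP}. Theorem~\ref{t1} is now proved.

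\section{Comparison with Known Results}\label{sec3}

The closest result is that of Chen and Yang~\cite{CY}, to whom the existence of a positively curved ergodic $2$-sphere is due. They also prove the Bernoulli property, which we do not claim for $g_a$. Their metric is obtained by realising a model return map through a Nash--Moser argument. We use a different, explicit surface, because ergodicity of $N$ alone is not enough for our proof. The linear bound~\eqref{eq:linear} is needed to dominate the shear in the factor $B$.

Burns and Gerber~\cite{BG94} and Burns, Gedeon, and Ruan~\cite{BGR} construct Bernoulli geodesic flows on product manifolds, including $\mathbb{S}^{n-2}\times\mathbb{S}^2$. They insert tubes into a non-positively curved manifold, so the Ricci curvature of their metrics is not positive. Our metrics have positive Ricci curvature. Being close to a product, they also have sectional curvature bounded below by an arbitrarily small negative number. Katok's ergodic examples of positive flag curvature~\cite{Katok} are non-reversible Finsler metrics.

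\subsection{Linked Twists and Partially Hyperbolic Products}

The use of rotationally symmetric caps goes back to Donnay~\cite{Donnay}. The maps~\eqref{eq:twist} are a spherical version of the linked twist maps studied in~\cite{BE}, and the form $\cQ$ defines invariant cones in the sense of Wojtkowski~\cite{Wojtkowski}. The passage from continuous cones to long invariant curves and ergodicity in Proposition~\ref{prop5} follows the approach of Burns and Gerber~\cite{BG89} and of Katok and Burns~\cite{KB}.

Shub and Wilkinson~\cite{SW} made the product of a symplectic map with a sufficiently hyperbolic Anosov map ergodic by a small perturbation. Avila, Bochi, and Wilkinson~\cite{ABW} deduced the ergodicity of certain perturbed products from accessibility on one normally hyperbolic submanifold. These results, like the general criterion of~\cite{BW}, require uniform partial hyperbolicity. Our flows do not have it, since the derivative grows at most linearly along the orbits over a corner geodesic.

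Scattering maps come from the theory of Arnold diffusion, see~\cite{DLS}. Systems of maps generated along homoclinic orbits were used by Nassiri and Pujals~\cite{NP} to obtain transitive sets, and by Paradela~\cite{Paradela} to construct ergodic measures. In Section~\ref{sec25}, we combine scattering maps with Pesin's theory and the averaging~\eqref{eq:RL} to treat the Liouville measure itself.

\end{document}
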